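\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\lc}{\mathsf{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\length}{length}
\newcommand{\sHom}{\mathscr{H}\!om}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
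\newtheorem{obs}[thm]{Observation}
\newtheorem{question}[thm]{Question}
\newtheorem{setting}[thm]{Setting}

\numberwithin{equation}{thm}
\setlist[enumerate]{label=(\roman*)}

\title[Connected components of moduli of bundles on $\bP^3$]{Connected components of the moduli spaces of stable rank-two bundles on $\bP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the number of connected components of the moduli space of stable
  rank-two vector bundles on complex projective three-space tends to infinity
  with the second Chern class.  This remains true if the underlying topological
  bundle is fixed: every normalized topological type with $c_2=n>0$ accounts for
  more than $n^{1/4}/16-2$ connected components.

  The components are distinguished by the maximal order of an unstable plane,
  which is a priori only upper semicontinuous.  We prove that it is a
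  deformation invariant whenever it is close to its largest possible value.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cB(e,n)$ be the moduli space of stable rank-two vector bundles on
$\bP^3=\bP^3_{\bC}$ with Chern classes $c_1=e\in\{0,-1\}$ and $c_2=n$.  The
description of these spaces is among the problems in Hartshorne's list
\cite{Har79}.  This paper concerns their connected components: when can two
stable bundles be deformed into each other through stable bundles?

There is a topological obstruction.  Atiyah and Rees \cite{AR76} showed that a
topological rank-two bundle on $\bP^3$ is determined by its Chern classes
together with, if $c_1$ is even, an invariant $\alpha\in\bZ/2$.  Hartshorne
\cite{Har78} used $\alpha$ to see that $\cB(0,n)$ can be disconnected.  Topology
thus explains at most two components.  On a fixed polarized surface, the moduli
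spaces with fixed determinant become irreducible for large $c_2$, by theorems of
Gieseker--Li \cite{GL96} and O'Grady \cite{OG96}.  On $\bP^3$, Ein \cite{Ein88}
showed that the number of \emph{irreducible} components of $\cB(0,n)$ is
unbounded, and further series of irreducible components have been found since,
see \cite{AJTT21} and the references there.  Such results leave open how the
components meet.  To decide this, one must control all locally free
specializations of a given bundle, and these need not be defined by a monad of
the same shape, \cite{Rao87}.  Coskun, Huizenga and Kopper \cite{CHK21} have
constructed moduli spaces with arbitrarily many connected components on
surfaces, where the surface depends on the number of components.  To our
knowledge, it was not known whether the number of connected components of
$\cB(e,n)$ is bounded.

\subsection{Connected components}

We show that it is unbounded, and that the analogue of the theorem for surfaces
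fails for every topological type, even at the level of connectedness.

\begin{thm}[= Theorem~\ref{thm:count}]\label{thmintro:1}
  Let $V$ be a topological complex vector bundle of rank two on $\bP^3$, with
  $c_1(V)=e\in\{0,-1\}$ and $c_2(V)=n>0$.  Then more than
  \[
  \tfrac{1}{16}\,n^{1/4}-2
  \]
  connected components of $\cB(e,n)$ consist of bundles that are topologically
  isomorphic to $V$.
\end{thm}

\subsection{Rigidity of unstable planes}

Given a bundle $E$ in $\cB(e,n)$, let $r(E)$ be the largest integer $r$ such that
$E(-r)|_H$ has a non-zero section for some plane $H\subset\bP^3$.  We call
\[
\delta(E):=n+e-2r(E)-1
\]
the \emph{defect} of $E$.  The defect is non-negative, and semicontinuity allows
it to drop under specialization.  Theorem~\ref{thmintro:1} comes from the fact
that it never drops to a small value.

\begin{thm}[= Theorem~\ref{thm:clopen}]\label{thmintro:2}
  Let $e\in\{0,-1\}$, and let $n$ and $\delta\geq0$ be integers such that $en$
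  is even and $n\geq256(\delta+1)^4$.  Then the bundles of defect $\delta$ form
  an open and closed subset of $\cB(e,n)$.  It is non-empty if and only if
  $n+e+\delta$ is odd.
\end{thm}

The case $\delta=0$ is essentially known.  Bundles with an unstable plane of
maximal order were studied by Hartshorne \cite[\S9]{Har80}, and they are among
the generalized null correlation bundles whose deformations were determined by
Ein \cite{Ein88}.  For $(e,n)=(0,5)$ they form the smooth component of dimension
$40$ that appears in \cite{AJTT21}.  This case yields at most one component of
each moduli space.

The difficulty in positive defect is the following.  The destabilizing section
on a plane $H$ vanishes on a finite scheme $Z$ of length about $r^2$.  Since we
need to treat \emph{every} bundle of given defect, $Z$ may be highly
non-reduced.  Away from $Z$, the section spans a line subbundle, which extends
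to the double plane $2H$.  We lift this subbundle, order by order, to a given
deformation of $E$.  The obstructions are linear functionals on $\bC[x,y]$ that
are supported on $Z$ and vanish on all polynomials up to degree about $2r$.  We
show that, modulo the effect of moving $H$, they are annihilated by polynomials
whose degree is bounded in terms of $\delta$ alone, independently of $Z$ and of
the order of the deformation.  For large $r$, they must then vanish.  The bound
is obtained from the derivative of the subbundle in the direction normal to $H$.
This is a section of the inverse square of the subbundle, and it is a unit at
all but boundedly many points of $Z$.

\subsection{Structure of the paper}

Section~\ref{sec:planes} studies a single bundle with an unstable plane.
Section~\ref{sec:local}, which is independent of it, contains a local result on
line bundles over thickenings of a punctured surface.  The two are combined in
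Section~\ref{sec:rigidity} to prove that unstable planes of large order persist
in deformations.  Bundles with prescribed defect are constructed in
Section~\ref{sec:existence}, and the main theorems are deduced in
Section~\ref{sec:components}.

\subsection{Notation and global conventions}

We work over $\bC$ and view Chern classes on projective spaces as integers.  A
rank-two bundle $E$ on $\bP^3$ is \emph{normalized} if $c_1(E)\in\{0,-1\}$.  It
is then stable if and only if $H^0(\bP^3,E)=0$.  We write $R:=\bC[[t]]$ and
$A_m:=R/(t^m)$.  If $X$ is a scheme over $\bC$, then $X_m:=X\times\Spec A_m$.  A
subscript $m$ on a sheaf denotes its reduction modulo $t^m$, and a bar over a
section denotes its reduction modulo $t$.

\section{Unstable planes}
\label{sec:planes}

This section attaches to an unstable plane a line subbundle on the double plane
and a finite scheme $W$.  Proposition~\ref{prop:residual} bounds the length of
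$W$ in terms of the defect.  Corollary~\ref{cor:CB} is the Cayley--Bacharach
statement that will be used to kill obstructions.

\subsection{Order and defect}

\begin{defn}[Order and defect]
  Let $E$ be a normalized rank-two bundle on $\bP^3$.  Given a plane $H$, set
  \[
  r(E,H):=\max\bigl\{j \mid H^0\bigl(H,E(-j)|_H\bigr)\neq0\bigr\}.
  \]
  Set $r(E):=\max_H r(E,H)$ and $\delta(E):=c_2(E)+c_1(E)-2r(E)-1$.
\end{defn}

If $E^*(j)$ is globally generated, then $E$ is a subbundle of a sum of copies of
$\sO(j)$, so that $r(E)\leq j$.  In particular, $r(E)$ is finite.

\begin{setting}\label{setting}
  Let $E$ be a stable bundle with Chern classes $e\in\{0,-1\}$ and $n$, and let
  $H$ be a plane with $r:=r(E,H)\geq0$.  Set
  \[
  \rho:=2r-e \qquad\text{and}\qquad \delta:=n-\rho-1.
  \]
  Choose a non-zero section $\sigma$ of $E(-r)|_H$.  By maximality of $r$, it
  gives an exact sequence
  \[
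  0\to\sO_H(r)\xrightarrow{\ \sigma\ }E|_H\to\sI_Z(e-r)\to0,
  \]
  where $Z\subset H$ is finite of length $n+r^2-er\geq r^2$.  Choose coordinates
  $[x:y:z:T]$ such that $H=\{T=0\}$ and such that $z$ does not vanish at any
  point of $Z$.  Near $Z$, we set $z=1$ and use $z$ to trivialize $\sO(1)$.
  Write
  \[
  D:=\{T^2=0\},\qquad H^\circ:=H\setminus Z,\qquad D^\circ:=D\setminus Z.
  \]
  For $p\in Z$, let $U_p:=\Spec\sO_{H,p}\setminus\{p\}$, and fix a frame of $E$
  at $p$ with determinant $z^e$.  In this frame, $\sigma=(\sigma_1,\sigma_2)$ is
  a regular sequence that generates $\sI_{Z,p}$.
\end{setting}

We use Matlis duality and Serre duality in the following form, see
\cite[Ch.~3]{BH98} for the former.

\begin{fact}[Cohomology of the punctured plane]\label{fact:duality}
  Set $\lc_p:=H^1(U_p,\sO)=H^2_p(\sO_H)$ and $\lc:=\bigoplus_{p\in Z}\lc_p$.
  \begin{enumerate}
  \item The sum of residues identifies $\lc$ with a $\bC[x,y]$-module of linear
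    functionals on $\bC[x,y]$.  If $Y$ is a subscheme of $H$ supported on $Z$,
    then the submodule annihilated by $\sI_Y$ is the dual space of
    $H^0(Y,\sO_Y)$.
  \item\label{il:serre} Restriction to the $U_p$ identifies
    $H^1\bigl(H^\circ,\sO(-j)\bigr)$ with the kernel of $\lc\to
    H^2\bigl(H,\sO(-j)\bigr)$.  This is the space of those $\mu\in\lc$ that
    vanish on all polynomials of degree $\leq j-3$.  \qed
  \end{enumerate}
\end{fact}

\subsection{Flags on the double plane}

Let $X\subset X'$ be a closed subscheme whose ideal $J$ has square zero, let $V$
be a vector bundle on $X'$, and let $L\subset V|_X$ be a line subbundle.  Recall
that $L$ extends locally to a subbundle of $V$, and that the differences of local
extensions define a class in $H^1\bigl(X,\sHom(L,V|_X/L)\otimes J\bigr)$, which
vanishes if and only if $L$ extends globally.  This obstruction is compatible
with localization.  For the subbundle $\sO(r)\subset E|_{H^\circ}$, the relevant
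$\sHom$-sheaf is $\sO_{H^\circ}(-\rho)$.

\begin{defn}[Flag]
  In Setting~\ref{setting}, let $\sE_m$ be a deformation of $E$ over $A_m$.  A
  \emph{flag} in $\sE_m$ is a line subbundle $\Lambda\subset\sE_m|_{D^\circ_m}$
  whose restriction to $H^\circ$ is $\sO(r)\subset E|_{H^\circ}$.
\end{defn}

\begin{obs}[Local form of a flag]\label{obs:local}
  A line subbundle of the trivial rank-two bundle on
  $(U_p)_m\times\Spec\bC[T]/(T^2)$ is the same as a pair $(L,w)$, where
  $L\subset\sO^2$ is a line subbundle on $(U_p)_m$ and $w\in\Gamma(L^{-2})$.
  Indeed, it is a morphism $(U_p)_m\to\bP^1$ together with a section of the
  pull-back of the tangent bundle.  Explicitly, if the subbundle is locally
  spanned by $s+Ts'$, then $L$ is spanned by $s$ and $w=(s\wedge s')\cdot
  s^{-2}$.
\end{obs}

The bundle $E$ itself contains a flag.  The obstruction lies in
$H^1\bigl(H^\circ,\sO(-\rho-1)\bigr)$, vanishes on every $U_p$ by
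Observation~\ref{obs:local}, and is therefore zero by Fact~\ref{fact:duality}.

\begin{notation}\label{not:W}
  Fix a flag $\Lambda_1$ in $E$.  For $p\in Z$, let $w_p\in\Gamma(U_p,\sO)=
  \sO_{H,p}$ be the function attached to it by Observation~\ref{obs:local},
  where $L$ is trivialized by $\sigma$.  Define subschemes $W,Z'\subseteq Z$ by
  \[
  \sI_{W,p}:=(\sigma_1,\sigma_2,w_p)\qquad\text{and}\qquad
  \sI_{Z',p}:=(\sI_{Z,p}:w_p).
  \]
  As $\sO_{Z'}$ and $\sO_W$ are the image and the cokernel of an endomorphism of
  $\sO_Z$, we have $\length Z=\length Z'+\length W$.
\end{notation}

\subsection{Reduction along the double plane}

The next proposition is a twofold application of Hartshorne's reduction step,
\cite[\S9]{Har80}.  It uses the following standard estimate.

\begin{lem}\label{lem:c2}
  Let $F$ be a reflexive sheaf of rank two on $\bP^3$ with $c_1(F)\leq0$ and
  $H^0\bigl(F(-1)\bigr)=0$.  Then $c_2(F)\geq0$.
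\end{lem}
\begin{proof}
  If $F$ is slope-semistable, then $4c_2\geq c_1^2$ by Bogomolov's inequality,
  \cite[Thm.~7.3.1]{HL10}.  Otherwise, $F$ has a saturated subsheaf $\sO(b)$
  with $c_1-b<b\leq0$, and then $c_2\geq b(c_1-b)\geq0$.
\end{proof}

\begin{prop}[The residual sheaf]\label{prop:residual}
  In Setting~\ref{setting}, we have $\delta\geq0$ and $\length W\leq
  \delta^2+2\delta$.  There is an exact sequence of sheaves on $H$,
  \begin{equation}\label{eq:G}
    0\to\sI_W(e-r-1)\to G\to\sI_{Z'}(r+1)\to0,
  \end{equation}
  such that $H^1\bigl(G(j)\bigr)=H^2\bigl(G(j)\bigr)=0$ for all
  $j\geq\delta^2+3\delta$.
\end{prop}

\subsection*{Proof of Proposition~\ref*{prop:residual}}

\subsubsection*{Step 1: Construction of $G$}

Let $F\subset E$ be the subsheaf of local sections whose restriction to
$D^\circ$ lies in $\Lambda_1$.  Away from $Z$, it is the kernel of a surjection
from $E$ to a line bundle on $D^\circ$, and hence locally free.  It is the
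push-forward of its restriction to $\bP^3\setminus Z$.  Thus $F$ is reflexive,
with $c_1(F)=e-2$ and $H^0(F)=0$.  The sheaf $G:=F(1)|_H$ is torsion free on
$H$.

Near $p\in Z$, expand a section of $E$ as $v_0+Tv_1+T^2v_2$ modulo $T^3$, with
$v_i\in\sO_{H,p}^2$.  By Observation~\ref{obs:local}, it lies in $F$ if and only
if
\[
v_0=a\sigma\quad\text{and}\quad\sigma\wedge v_1=aw_p\qquad
\text{for some }a\in\sO_{H,p}.
\]
The image of $F|_H\to E|_H$ is therefore $\sI_{Z'}(r)$.  The kernel is $(F\cap
TE)/TF$.  Modulo $T^3E\subset TF$, the sections of $F\cap TE$ are those of the
form $Tb\sigma+T^2v_2$, and such a section lies in $TF$ if and only if
$\sigma\wedge v_2-bw_p=0$.  The kernel is thus locally isomorphic to $\sI_W$, and
its twist is determined by $c_1(F)$.  This gives \eqref{eq:G}, and with it
\[
c_1(G)=e\qquad\text{and}\qquad c_2(G)=(e-r-1)(r+1)+\length Z=\delta.
\]
Lemma~\ref{lem:c2}, applied to $F(1)$, shows that $\delta\geq0$.

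\subsubsection*{Step 2: Bounds}

Let $s$ be maximal with $H^0\bigl(G^{**}(-s)\bigr)\neq0$.  A non-zero section of
$G^{**}(-s)$ has finite zero scheme and induces an exact sequence
\begin{equation}\label{eq:HN}
  0\to\sI_{Y_1}(s)\to G\to\sI_{Y_2}(e-s)\to0,
\end{equation}
where $Y_1,Y_2\subset H$ are finite, of total length $N:=\delta+s^2-es$.  The
kernel of $F(1)\to\sI_{Y_2}(e-s)$ is a reflexive sheaf on $\bP^3$ with $c_1=e-1$
and $c_2=\delta-s$.  Lemma~\ref{lem:c2} gives $s\leq\delta$.  It follows that
$H^2\bigl(G(\delta)\bigr)$, which is dual to
$H^0\bigl(G^{**}(-e-3-\delta)\bigr)$, vanishes.  Since
$\chi\bigl(G(\delta)\bigr)=(\delta+1)(\delta+2+e)-\delta>0$, we also get
$s\geq-\delta$.  Hence $N\leq\delta^2+2\delta$.

The ideal sheaf of a finite subscheme of $H$ of length at most $N$ has no higher
cohomology in twists $\geq N-1$.  The asserted vanishing now follows from
\eqref{eq:HN}.

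Finally, the subsheaf in \eqref{eq:G} is saturated, so that $\sO_W$ injects into
$G^{**}/G$.  The length of the latter is $N-c_2\bigl(G^{**}(-s)\bigr)\leq N$.
\qed

\begin{cor}[Cayley--Bacharach property of $Z'$]\label{cor:CB}
  In Setting~\ref{setting}, assume that $i_0:=r-(\delta+1)(\delta+2)$ is
  non-negative.  Then there is an element $\omega\in\lc$ such that for all
  $0\leq i\leq i_0$, the map $f\mapsto f\omega$ is an isomorphism from the space
  of polynomials in $\bC[x,y]$ of degree $\leq i$ onto
  \[
  \bigl\{\mu\in\lc \mid \sI_{Z'}\cdot\mu=0,\text{ and $\mu$ vanishes on
    polynomials of degree}\leq\rho-1-i\bigr\}.
  \]
\end{cor}
\begin{proof}
  Twist \eqref{eq:G} by $r-e-2-i\geq\delta^2+3\delta$.  We obtain isomorphisms
  \[
  H^1\bigl(\sI_{Z'}(\rho-1-i)\bigr)\cong H^2\bigl(\sI_W(-3-i)\bigr)
  =H^2\bigl(\sO_H(-3-i)\bigr),
  \]
  compatible with multiplication by forms.  The dual of the left side is the
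  space displayed in the statement, and the dual of the right side is
  $H^0\bigl(\sO_H(i)\bigr)$.  Let $\omega$ correspond to $1\in H^0(\sO_H)$.
\end{proof}

\section{Line bundles on thickenings of a punctured surface}
\label{sec:local}

Throughout this section, $B:=\bC[x,y]_{(x,y)}$, $U$ is its punctured spectrum and
$\lc_0:=H^1(U,\sO)$.  Our aim is Proposition~\ref{prop:tame}.  What matters there
is that the exponent does not depend on the order $m$ of the thickening.

\subsection{Notation and known facts}

We have $\Gamma(U_m,\sO)=B\otimes A_m$ and $\Pic(U)=0$.  The exponential
identifies $\Pic(U_m)$ with $\lc_0\otimes tA_m$.  In particular, $\Pic(U_m)$ is
torsion free.

\begin{notation}
  Let $L$ be a line bundle on $U_m$, and fix a trivialization of $L_1$.  Write
  $I(L)\subseteq B$ for the image of $\Gamma(L)\to\Gamma(L_1)=B$.  This is an
  ideal, which does not depend on the trivialization.

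  An \emph{extension} of $L$ is a line bundle $L'$ on $U_{m+1}$ with an
  isomorphism $L'_m\cong L$.  For every $j\in\bZ$, the sequence
  $0\to\sO_U\xrightarrow{t^m}(L')^j\to L^j\to0$ has a connecting map, which we
  denote by
  \[
  \beta_{L'}:\Gamma(L^j)\to\lc_0.
  \]
  A section lifts to $(L')^j$ if and only if it lies in the kernel of
  $\beta_{L'}$.

  The transition functions of two extensions $L'$ and $L''$ differ by factors
  $1+t^m\theta_{ab}$, for a cocycle $(\theta_{ab})$.  With the appropriate sign,
  its class $\theta\in\lc_0$ satisfies
  \begin{equation}\label{eq:change}
    \beta_{L''}(s)=\beta_{L'}(s)+j\,\bar s\,\theta
    \qquad\text{for all }s\in\Gamma(L^{-j}).
  \end{equation}
\end{notation}

\subsection{Line bundles with many sections}

\begin{lem}[Sections of the inverse]\label{lem:inverse}
  Let $M$ be a line bundle on $U_m$.  If $I(M)$ has colength at most $\nu$, then
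  so does $I(M^{-1})$.
\end{lem}
\begin{proof}
  Set $N:=M^{-1}$.  For $1\leq j<m$, let $C_j\subseteq\lc_0$ be the image of
  $\beta_j:=\beta_{N_{j+1}}:\Gamma(N_j)\to\lc_0$, and set $C_0:=0$.  The kernel
  of $\Gamma(N_j)\to B$ is $t\cdot\Gamma(N_{j-1})$, and
  $\beta_j(ts)=\beta_{j-1}(s)$.  Hence $C_{j-1}\subseteq C_j$, and $\beta_j$
  induces an isomorphism
  \[
  I(N_j)/I(N_{j+1})\cong C_j/C_{j-1}.
  \]
  The colength of $I(N)$ is therefore the length of $C_{m-1}$.

  A section $s$ of $M$ is a morphism $N\to\sO$, which commutes with connecting
  maps.  Those of the trivial bundle vanish, so $\bar s\cdot C_{m-1}=0$.  Thus
  $C_{m-1}$ is annihilated by $I(M)$, and has length at most $\nu$ by Matlis
  duality.
\end{proof}

The next lemma is a finite-order form of the Mittag-Leffler argument that is
familiar from Lefschetz theorems for local Picard groups, compare \cite{Kol13}.

\begin{lem}[Triviality to proportional order]\label{lem:gap}
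  Let $M$ be a line bundle on $U_m$.  If $I(M)$ has colength at most $\nu$, then
  $M_a$ is trivial, where $a:=\lceil m/(\nu+1)\rceil$.
\end{lem}
\begin{proof}
  The chain $B=I(M_1)\supseteq\dots\supseteq I(M_m)$ contains at most $\nu+1$
  distinct ideals.  There is thus an index $j\leq m-a+1$ with
  \[
  I(M_j)=I(M_{j+1})=\dots=I(M_{j+a-1})=:I.
  \]
  Let $P$ be the image of $\Gamma(M_{j+a-1})\to\Gamma(M_a)$, and let
  $P^i\subseteq P$ be the submodule of sections that vanish modulo $t^i$.  If
  $0\leq i<a$, every element of $P^i$ is the image of $t^is$ for some
  $s\in\Gamma(M_{j+a-1-i})$, and then $\bar s\in I$.  It follows that
  multiplication by $t^i$ induces isomorphisms $I=P/P^1\to P^i/P^{i+1}$, and
  that $P^i=t^iP$.  So $P$ is a finite $B\otimes A_a$-module, flat over $A_a$,
  with $P/tP\cong I$.

  Since $I$ has projective dimension at most one over $B$, flatness implies that
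  $P$ has a resolution of length at most one by finite free $B\otimes
  A_a$-modules.  Since $I$ has finite colength, $P$ restricts to $M_a$ on $U_a$.
  Taking determinants shows that $M_a$ is trivial.
\end{proof}

\subsection{Extensions with bounded obstructions}

\begin{prop}\label{prop:tame}
  Let $L$ be a line bundle on $U_m$ such that $I(L^{-2})$ has colength at most
  $\nu$.  Then there is an extension $L'$ of $L$ such that
  \[
  (xy^2)^{2\nu(\nu+1)}\cdot\beta_{L'}(s)=0
  \qquad\text{for all $j\in\bZ$ and all $s\in\Gamma(L^j)$.}
  \]
\end{prop}
\begin{proof}
  Set $M:=L^{-2}$ and $a:=\lceil m/(\nu+1)\rceil$.  By Lemma~\ref{lem:inverse},
  both $I(M)$ and $I(M^{-1})$ contain $(x,y)^\nu$.  Choose
  $s_x,s_y\in\Gamma(M)$ and $s'\in\Gamma(M^{-1})$ with reductions $x^\nu$,
  $y^\nu$ and $y^\nu$, respectively.  By Lemma~\ref{lem:gap}, the trivialization
  of $M_1$ extends to $M_a$.  This turns $s_x$ and $s_y$ into elements of
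  $B\otimes A_a$, which we lift to $g_x,g_y\in B\otimes A_m$.

  The sections $s_x/g_x$ and $s_y/g_y$ generate $M$ on $\{x\neq0\}$ and on
  $\{y\neq0\}$, and they agree modulo $t^a$.  Their ratio is
  \[
  \frac{(s_xs')\,g_y}{(s_ys')\,g_x}=1+\frac{t^av}{g},
  \qquad\text{where }g:=(s_ys')\,g_x\text{ and }v\in B\otimes A_m.
  \]
  Note that $\bar g=(xy^2)^\nu$.  Lift $v$ and $g$ to $B\otimes A_{m+1}$, and set
  $\tau:=1+t^av/g$.  As $a(\nu+2)\geq m+1$, the binomial series
  \[
  \tau^{j/2}=\sum_{i=0}^{\nu+1}\binom{j/2}{i}\Bigl(\frac{t^av}{g}\Bigr)^i
  \]
  terminates as indicated, and $g^{\nu+1}\tau^{j/2}\in B\otimes A_{m+1}$ for all
  $j\in\bZ$.

  Let $L'$ be the line bundle on $U_{m+1}$ with generators $u_x$ on $\{x\neq0\}$
  and $u_y$ on $\{y\neq0\}$, glued by $u_x=\tau^{-1/2}u_y$.  Then
  $(L'_m)^{-2}\cong M$.  Since $\Pic(U_m)$ is torsion free, $L'_m\cong L$.  For
  every $j$, the formula
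  \[
  \gamma_j:=g^{\nu+1}u_x^j=g^{\nu+1}\tau^{-j/2}u_y^j
  \]
  defines a global section of $(L')^j$.  If $s\in\Gamma(L^j)$, then
  $g^{2\nu+2}s=(\gamma_{-j}s)\cdot\gamma_j$ lifts to $(L')^j$, because the
  function $\gamma_{-j}s\in B\otimes A_m$ lifts to $B\otimes A_{m+1}$.  Thus
  $\bar g^{2\nu+2}\beta_{L'}(s)=0$.
\end{proof}

\section{Deformation rigidity of unstable planes}
\label{sec:rigidity}

For bundles on $\bP^2$, the degree of the maximal destabilizing subsheaf can jump
to arbitrarily large values in a family, as Str{\o}mme showed in \cite{Str83}.
This section shows that the restrictions of a bundle on $\bP^3$ are much more
rigid.

\begin{thm}[Persistence of unstable planes]\label{thm:rigidity}
  In Setting~\ref{setting}, assume that $r\geq108(\delta+1)^4$.  Let $\sE$ be a
  vector bundle on $\bP^3_R$ with special fiber $E$.  Then there is a plane
  $\mathscr{H}\subset\bP^3_R$, with special fiber $H$, such that
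  $H^0\bigl(\mathscr{H},\sE(-r)|_{\mathscr{H}}\bigr)\neq0$.
\end{thm}

\subsection*{Proof of Theorem~\ref*{thm:rigidity}}

We construct flags in all $\sE_m$ by induction, adjusting the coordinate $T$ as
we go along.  Steps~2--5 contain the inductive step.

\subsubsection*{Step 1: Numerical preparations}

For $p\in Z$, set
\[
\nu_p:=3\length\sO_{W,p},\qquad d_p:=6\nu_p(\nu_p+1),\qquad d:=\sum_{p\in Z}d_p.
\]
The quotient $\sI_{W,p}/\bigl(\sI_{Z,p}^2+(w_p)\bigr)$ is an $\sO_{W,p}$-module
with two generators.  The ideal $\sI_{Z,p}^2+(w_p)$ therefore has colength at
most $\nu_p$.

Write $q:=(\delta+1)^2$.  Proposition~\ref{prop:residual} gives $\length W\leq
q-1$, so that $d\leq18(q-1)(3q-2)$.  Since $(\delta+1)(\delta+2)\leq2q$ and
$r\geq108q^2$, the number $i_0$ of Corollary~\ref{cor:CB} satisfies
\begin{equation}\label{eq:num}
  2d+1\leq i_0\leq\rho,\qquad\text{and also}\qquad\length Z>2\length W.
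\end{equation}
Consider the coprime polynomials of degree $d$,
\[
f_1:=\prod_{p\in Z}\bigl(x-x(p)\bigr)^{d_p}\qquad\text{and}\qquad
f_2:=\prod_{p\in Z}\bigl(y-y(p)\bigr)^{d_p}.
\]

\begin{claim}\label{claim:functionals}
  Let $\mu\in\lc$.
  \begin{enumerate}
  \item\label{il:f1} If $\mu$ vanishes on polynomials of degree $\leq\rho-3$ and
    $f_1\mu=f_2\mu=0$, then $\mu=0$.
  \item\label{il:f2} If $\mu$ vanishes on polynomials of degree $\leq\rho-2$ and
    $f_1\mu$, $f_2\mu$ are annihilated by $\sI_{Z'}$, then $\mu=h\omega$ for a
    polynomial $h$ of degree $\leq1$.
  \end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:functionals}]
  The algebra $\bC[x,y]/(f_1,f_2)$ is spanned by monomials of degree at most
  $2d-2\leq\rho-3$.  This proves \ref{il:f1}.

  For \ref{il:f2}, Corollary~\ref{cor:CB} gives polynomials $g_i$ of degree
  $\leq d+1$ with $f_i\mu=g_i\omega$.  The polynomial $f_2g_1-f_1g_2$ annihilates
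  $\omega$ and has degree at most $2d+1\leq i_0$, so it is zero.  Hence
  $g_i=hf_i$, with $\deg h\leq1$.  Now apply \ref{il:f1} to $\mu-h\omega$.
\end{proof}

\subsubsection*{Step 2: Local data}

Let $m\geq1$, and assume that $\sE_m$ contains a flag $\Lambda_m$ that reduces to
$\Lambda_1$.  Set $L:=\Lambda_m|_{H^\circ_m}$.  For each $p\in Z$, lift the frame
of $E$ at $p$ to a frame of $\sE_{m+1}$.

On $(U_p)_m$, the inclusion $L\subset\sO^2$ is given by two sections
$\tilde\sigma_1,\tilde\sigma_2\in\Gamma(L^{-1})$ that reduce to
$\sigma_1,\sigma_2$.  Observation~\ref{obs:local} provides a section
$w\in\Gamma(L^{-2})$ that reduces to $w_p$.  The sections
$\tilde\sigma_i\tilde\sigma_j$ and $w$ show that
\[
I\bigl(L^{-2}|_{(U_p)_m}\bigr)\supseteq\sI_{Z,p}^2+(w_p),
\]
an ideal of colength at most $\nu_p$.

Call $\varphi\in\sO_{H,p}$ a \emph{test function} if
$\varphi=(\xi\eta^2)^{2\nu_p(\nu_p+1)}$ for some affine-linear coordinates
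$\xi,\eta$ centered at $p$.  For every test function $\varphi$,
Proposition~\ref{prop:tame} gives an extension $L^\varphi$ of $L|_{(U_p)_m}$ with
$\varphi\cdot\beta_{L^\varphi}=0$ on all powers of $L$.  Binary forms of degree
$d_p$ are an irreducible representation of $GL_2$, so the test functions generate
the $d_p$-th power of the maximal ideal.  In particular, any ideal of
$\sO_{H,p}$ that contains all test functions contains $f_1$ and $f_2$.

\subsubsection*{Step 3: Lifting on the plane}

Let $\mu_0\in H^1\bigl(H^\circ,\sO(-\rho)\bigr)\subseteq\lc$ be the obstruction
to extending $L$ to a line subbundle of $\sE_{m+1}|_{H^\circ_{m+1}}$.

Given $p$ and a test function $\varphi$, lift
$(\tilde\sigma_1,\tilde\sigma_2)$ to pairs of sections of $(L^\varphi)^{-1}$ on
an affine cover of $U_p$.  These pairs define local extensions of the subbundle
$L$.  Comparing them on overlaps, we find that the component of $\mu_0$ at $p$ is
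\[
\pm\bigl(\sigma_1\cdot\beta_{L^\varphi}(\tilde\sigma_2)
-\sigma_2\cdot\beta_{L^\varphi}(\tilde\sigma_1)\bigr).
\]
This is annihilated by $\varphi$.  Hence $f_1\mu_0=f_2\mu_0=0$, and $\mu_0=0$ by
Fact~\ref{fact:duality} and Claim~\ref{claim:functionals}.  Choose a line
subbundle $L^+\subset\sE_{m+1}|_{H^\circ_{m+1}}$ that extends $L$.

\subsubsection*{Step 4: The obstruction on the double plane}

The subbundles $\Lambda_m$ and $L^+$ agree on $D^\circ_m\cap H^\circ_{m+1}=
H^\circ_m$.  They glue to a line subbundle $\Lambda_Y\subset\sE_{m+1}|_Y$ on the
union
\[
Y:=D^\circ_m\cup H^\circ_{m+1}\subset D^\circ_{m+1}.
\]
The ideal of $Y$ in $D^\circ_{m+1}$ is generated by $t^mT$ and isomorphic to
$\sO_{H^\circ}(-1)$.  The obstruction to extending $\Lambda_Y$ to a flag in
$\sE_{m+1}$ is thus a class
\[
\mu_1\in H^1\bigl(H^\circ,\sO(-\rho-1)\bigr)\subseteq\lc.
\]
By Observation~\ref{obs:local}, extending $\Lambda_Y$ over an open subset of
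$U_p$ means lifting $w$ to a section of $(L^+)^{-2}$.  The component of $\mu_1$
at $p$ is therefore $\beta_{L^+}(w)$.

\begin{claim}\label{claim:mu1}
  We have $\mu_1=h_1\omega$, for a polynomial $h_1$ of degree $\leq1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:mu1}]
  Given $p$ and a test function $\varphi$, let $\theta\in\lc_p$ be the class
  that compares the two extensions $L^\varphi$ and $L^+$, as in
  \eqref{eq:change}.  Since $L^+$ is a subbundle of $\sO^2$, the sections
  $\tilde\sigma_i$ lift to $(L^+)^{-1}$.  Hence
  \[
  0=\beta_{L^+}(\tilde\sigma_i)=\beta_{L^\varphi}(\tilde\sigma_i)+\sigma_i\theta,
  \]
  and $\varphi\theta$ is annihilated by $\sI_{Z,p}$.  It follows that
  \[
  \varphi\cdot\beta_{L^+}(w)
  =\varphi\cdot\beta_{L^\varphi}(w)+2w_p\varphi\theta=2w_p\varphi\theta
  \]
  is annihilated by $\sI_{Z',p}=(\sI_{Z,p}:w_p)$.  As this holds for all $p$ and
  $\varphi$, both $f_1\mu_1$ and $f_2\mu_1$ are annihilated by $\sI_{Z'}$.  We
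  conclude by Fact~\ref{fact:duality} and Claim~\ref{claim:functionals}.
\end{proof}

\subsubsection*{Step 5: Moving the plane}

Given a linear form $h$ in $x,y,z$, let $\psi_h$ be the automorphism
\[
[x:y:z:T]\mapsto[x:y:z:T+t^mh]
\]
of $\bP^3_R$.  It is the identity modulo $t^m$, so $\Lambda_m$ is also a flag in
$(\psi_h^*\sE)_m$.  We equip $\psi_h^*\sE_{m+1}$ with the pulled-back frames.  The
local data $(L,w)$ are then unchanged.  Since $t^{2m}=0$ in $A_{m+1}$, the map
$\psi_h$ sends $H^\circ_{m+1}$ into $Y$.  The pull-back of $\Lambda_Y$ is thus a
line subbundle $L^+_h\subset\psi_h^*\sE|_{H^\circ_{m+1}}$ that extends $L$.  Let
$\mu_1(h)$ be the obstruction of Step~4 for $\psi_h^*\sE$ and $L^+_h$.  Its
component at $p$ is $\beta_{L_h^+}(w)$.

\begin{claim}\label{claim:move}
  There is a constant $c\in\bC^*$ such that $\mu_1(h)=\mu_1+c\,h\,\omega$ for
  all $h$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:move}]
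  Fix $p\in Z$.  Let $\varepsilon_p\in\lc_p$ be the image of $1$ under the
  connecting map of the Koszul sequence on $U_p$,
  \[
  0\to\sO\xrightarrow{\ \sigma\ }\sO^2\xrightarrow{\ \sigma\wedge(-)\ }\sO\to0.
  \]
  The annihilator of $\varepsilon_p$ is $\sI_{Z,p}$.  On the members of an affine
  cover of $U_p$, the bundle $\Lambda_Y$ is spanned by vectors $s_a+Ts'_a$,
  where $s_a$ spans $L^+$, $\bar s_a=\sigma$ and $\sigma\wedge\bar s'_a=w_p$.
  Then $\bar s'_a-\bar s'_b=c_{ab}\,\sigma$, for a cocycle $(c_{ab})$ with class
  $\pm w_p\varepsilon_p$.  The bundle $L^+_h$ is spanned by the vectors
  $s_a+t^mh\,\bar s'_a$, so its transition functions are those of $L^+$,
  multiplied by $1+t^mh\,c_{ab}$.  Equation~\eqref{eq:change} yields
  \[
  \mu_1(h)=\mu_1+h\,\omega',\qquad\text{where }
  \omega':=\pm2\,\bigl(w_p^2\varepsilon_p\bigr)_{p\in Z}\in\lc.
  \]
  The element $\omega'$ is annihilated by $\sI_{Z'}$.  Both $\mu_1(h)$ and
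  $\mu_1$ vanish on polynomials of degree $\leq\rho-2$, for every $h$.  Hence
  $\omega'$ vanishes on polynomials of degree $\leq\rho-1$, and
  Corollary~\ref{cor:CB} shows that $\omega'=c\,\omega$ for a constant $c$.

  If $c=0$, then $w_p^2\in\sI_{Z,p}$, that is, $w_p\in\sI_{Z',p}$ for all $p$.
  This means that $Z'\subseteq W$, and therefore $\length Z\leq2\length W$,
  contradicting \eqref{eq:num}.
\end{proof}

By Claims~\ref{claim:mu1} and \ref{claim:move}, there is a linear form $h$ with
$\mu_1(h)=0$.  After replacing $\sE$ by $\psi_h^*\sE$, which does not affect
$\sE_m$, the flag $\Lambda_m$ extends to a flag $\Lambda_{m+1}$ in $\sE_{m+1}$.

\subsubsection*{Step 6: End of proof}

The composition of the automorphisms chosen for $m=1,2,\dots$ converges
$t$-adically to a linear automorphism of $\bP^3_R$ that is the identity modulo
$t$.  Pulling back by it, we may assume that $\sE$ has a compatible system of
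flags $(\Lambda_m)_{m\geq1}$.  We show that $\mathscr{H}:=H\times\Spec R$ then has
the required property.

Set $L_m:=\Lambda_m|_{H^\circ_m}$, and fix $m$ and $p$.  By Step~2,
Lemma~\ref{lem:gap} applies to the inverse square of $L_{(\nu_p+1)m}$ near $p$.
It shows that $L_m^{-2}$ is trivial on $(U_p)_m$, and so is $L_m$.  Consequently,
$L_m$ extends to a line bundle on $H_m$.  This extension reduces to $\sO_H(r)$,
and is thus isomorphic to $\sO_{H_m}(r)$, because $H^1(H,\sO_H)=0$.  The
inclusion $L_m\subset\sE_m|_{H^\circ_m}$ extends across $Z$.  It follows that
$\sigma$ lifts to a section of $\sE_m(-r)|_{H_m}$, for every $m$.

The sets of such lifts form an inverse system of non-empty, finite-dimensional
affine spaces, whose limit is non-empty.  By the theorem on formal functions,
$\sigma$ lifts to a section of $\sE(-r)|_{\mathscr{H}}$.  \qed

\section{Bundles with prescribed defect}
\label{sec:existence}

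We now produce stable bundles of any given defect.  The monad below is the one
that Str{\o}mme used to degenerate bundles on $\bP^2$, see \cite[\S4]{Str83} and
\cite[\S5.1]{AKW14}, with the equation of a plane in place of the deformation
parameter.  If the bundle $F$ in it is split, it defines a generalized null
correlation bundle in the sense of \cite{Ein88}.

\begin{construction}\label{cons}
  Let $e\in\{0,-1\}$, $\delta\geq0$ and $r\geq\delta+2$ be integers, with
  $e\delta$ even.  Let $C\subset\bP^3$ be a disjoint union of $\delta+1$ lines if
  $e=0$, and of $\delta/2+1$ smooth conics if $e=-1$.  Then
  $\omega_C\cong\sO_C(-2-e)$.  The Hartshorne--Serre correspondence,
  \cite[Thm.~1.1]{Har78}, gives a vector bundle $F$ and an exact sequence
  \[
  0\to\sO(e-1)\to F\to\sI_C(1)\to0.
  \]
  We read off that $c_1(F)=e$, $c_2(F)=\delta$ and
  $H^0\bigl(F(-1)\bigr)=H^1\bigl(F(-2)\bigr)=0$.  As $\sI_C$ is the product of
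  the ideals of the components of $C$, the bundle $F(\delta+2)$ is globally
  generated.  In particular, $r(F)\leq\delta+2\leq r$.

  Let $H=\{T=0\}$ be a plane.  Choose a section $\tau$ of $F(r+1-e)$ with
  finitely many zeros on $H$, and a form $\Phi$ of degree $2r+1-e$ that vanishes
  at none of them.  Since $T$, $\tau$ and $\Phi$ have no common zero,
  \begin{equation}\label{eq:monad}
    \sO(e-r-1)\xrightarrow{(T,\,\tau,\,-\Phi)^t}\sO(e-r)\oplus F\oplus\sO(r)
    \xrightarrow{(\Phi,\,\tau\wedge(-),\,T)}\sO(r+1)
  \end{equation}
  is a monad.  Its cohomology is a rank-two vector bundle $E$.
\end{construction}

\begin{prop}\label{prop:existence}
  The bundle $E$ of Construction~\ref{cons} is stable, with
  \[
  c_1(E)=e,\qquad c_2(E)=\delta+2r+1-e,\qquad r(E)=r,\qquad
  h^1\bigl(E(-2)\bigr)=\tbinom{r+1}{2}.
  \]
  In particular, $\delta(E)=\delta$.
\end{prop}
\begin{proof}
  The Chern classes follow from \eqref{eq:monad}.  Line bundles on $\bP^3$ and on
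  planes have no first cohomology.  Every section of a twist of $E$, or of its
  restriction to a plane, therefore comes from a section of the middle term that
  lies in the kernel of the second map.

  A section of $E$ is thus given by $v\in H^0(F)$ and a form $g$ of degree $r$
  with $\tau\wedge v+Tg=0$.  As $\tau|_H$ has finitely many zeros, $v|_H$ is the
  product of $\tau|_H$ and a form of degree $e-r-1<0$.  Hence $v|_H=0$.  Since
  $H^0\bigl(F(-1)\bigr)=0$, we get $v=0$ and $g=0$.  So $E$ is stable.

  On $H$, the summand $\sO_H(r)$ lies in the kernel of the second map and gives
  a non-zero section of $E(-r)|_H$.  The middle term, twisted by $-r-1$, has no
  sections on any plane.  This shows $r(E)=r$.

  Finally, $F(-2)$ has no cohomology in degrees $0$ and $1$, so that
  $H^1\bigl(E(-2)\bigr)$ is the cokernel of $T:H^0\bigl(\sO(r-2)\bigr)\to
  H^0\bigl(\sO(r-1)\bigr)$.  This is $H^0\bigl(\sO_H(r-1)\bigr)$.
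\end{proof}

\section{Connected components and topological types}
\label{sec:components}

It remains to translate Theorem~\ref{thm:rigidity} into a statement about moduli
spaces, and to compare the result with the topological classification.

\subsection{The defect on the moduli space}

\begin{thm}[Small defects are deformation invariant]\label{thm:clopen}
  Let $e\in\{0,-1\}$, and let $n$ and $\delta\geq0$ be integers such that $en$
  is even and $n\geq256(\delta+1)^4$.  Then the set $\cB_\delta(e,n)$ of bundles
  of defect $\delta$ is open and closed in $\cB(e,n)$.  It is non-empty if and
  only if $n+e+\delta$ is odd.
\end{thm}
\begin{proof}
  The moduli space is the geometric quotient of a scheme $Q$ of finite type that
  carries a family of bundles, \cite[Thm.~4.3.3]{HL10}.  Set
  $r_0:=\lceil(n+e-1-\delta)/2\rceil$, and note that $r_0\geq108(\delta+1)^4$.
  Let $\Sigma\subseteq Q$ be the image of the set of points $(E,H)\in
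  Q\times(\bP^3)^\vee$ with $H^0\bigl(E(-r_0)|_H\bigr)\neq0$.  By semicontinuity
  and properness, $\Sigma$ is closed.  Its closed points are the bundles of
  defect at most $\delta$.

  Suppose that $\Sigma$ is not open.  Then some irreducible curve in $Q$ meets
  $\Sigma$ without being contained in it.  Normalizing and completing, we find a
  morphism $\Spec R\to Q$ that maps the closed point into $\Sigma$ and the
  generic point into the complement.  Let $\sE$ be the corresponding family and
  $E$ its special fiber.  Then $0\leq\delta(E)\leq\delta$ by
  Proposition~\ref{prop:residual}, so that
  $r(E)\geq r_0\geq108\bigl(\delta(E)+1\bigr)^4$.  By
  Theorem~\ref{thm:rigidity}, $\sE\bigl(-r(E)\bigr)$ has a non-zero section on a
  plane over $R$.  This section remains non-zero on the generic fiber, so the
  generic point does map into $\Sigma$, a contradiction.

  The locus of defect at most $\delta$ is thus open and closed in $\cB(e,n)$.
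  The same holds for $\delta-1$, the locus being empty if $\delta=0$.  This
  proves the first assertion.

  The parity condition is necessary by definition of the defect.  If it holds,
  then $e\delta$ is even, and Proposition~\ref{prop:existence} with $r=r_0$
  provides a point of $\cB_\delta(e,n)$.
\end{proof}

\subsection{Comparison with the topological classification}

\begin{fact}[Topological classification, \cite{AR76}]\label{fact:AR}
  The Chern classes $e\in\{0,-1\}$ and $n$ of a topological rank-two bundle on
  $\bP^3$ satisfy $en\equiv0\bmod2$.  If $e=-1$, they determine the bundle.  If
  $e=0$, there are two bundles for each $n$, distinguished by an invariant
  $\alpha\in\bZ/2$.  For a stable algebraic bundle $E$ with $c_1=0$, one has
  $\alpha(E)=h^1\bigl(E(-2)\bigr)\bmod2$.  \qed
\end{fact}

\begin{thm}[Number of connected components]\label{thm:count}
  Let $V$ be a topological complex vector bundle of rank two on $\bP^3$, with
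  $c_1(V)=e\in\{0,-1\}$ and $c_2(V)=n>0$.  Then more than $n^{1/4}/16-2$
  connected components of $\cB(e,n)$ consist of bundles that are topologically
  isomorphic to $V$.
\end{thm}
\begin{proof}
  The topological type is constant on connected components.  By
  Theorem~\ref{thm:clopen}, it suffices to count the integers $\delta$ with
  $0\leq\delta\leq n^{1/4}/4-1$ that occur as the defect of a stable bundle of
  topological type $V$.

  This range contains $\lfloor n^{1/4}/32\rfloor$ disjoint blocks of eight
  consecutive integers.  In each block, four values of $\delta$ make
  $n+e+\delta$ odd.  They are realized by the bundles of
  Construction~\ref{cons}, for four consecutive values of $r$.  If $e=-1$, all
  four bundles have type $V$.  If $e=0$, exactly two of them do, by
  Proposition~\ref{prop:existence} and Fact~\ref{fact:AR}, because
  $\binom{r+1}{2}$ is odd precisely for $r\equiv1,2\bmod4$.  We obtain at least
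  $2\lfloor n^{1/4}/32\rfloor>n^{1/4}/16-2$ components.
\end{proof}

The Kobayashi--Hitchin correspondence, \cite{LT95}, is a homeomorphism between
the moduli space of stable holomorphic structures on a smooth Hermitian bundle
and the moduli space of irreducible Hermitian--Einstein connections on it.  This
gives the following reformulation.

\begin{cor}
  Let $V$ be a smooth Hermitian bundle of rank two on $\bC\bP^3$, with
  $c_1(V)\in\{0,-1\}$ and $c_2(V)=n>0$.  The moduli space of irreducible
  Hermitian--Einstein connections on $V$, for the Fubini--Study metric, has more
  than $n^{1/4}/16-2$ connected components.  \qed
\end{cor}

\subsection{Concluding remarks}

Both stability and local freeness are used in the proofs.  Our results say
nothing about deformations through arbitrary unstable bundles, or about the
connectedness of the Gieseker compactification.  Nor do we claim that the sets
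$\cB_\delta(e,n)$ are connected.  The exponent $1/4$ is the result of two
quadratic estimates, in Propositions~\ref{prop:residual} and \ref{prop:tame}, and
we have no reason to think that it is optimal.

\begin{question}
  Is there a constant $\epsilon>0$ such that $\cB_\delta(e,n)$ is open and closed
  whenever $\delta\leq\epsilon n$?  Does the number of connected components of
  $\cB(0,n)$ grow faster than every power of $n$?
\end{question}

\end{document}
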